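\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\WP}{Weil-Petersson}
\newcommand{\TS}{Teichm\"{u}ller space}
\newcommand{\bp}{\mathbf{o}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\pr}{\mathfrak{p}}
\newcommand{\tw}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the {\WP} Boundary at Infinity of {\TS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

One of the first things to know about a negatively curved space is the list of ways in which a geodesic can go to infinity. For {\TS} this list is expected to be written in terms of laminations on the surface.

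Throughout, $S$ is a connected oriented surface of genus $g$ with $n$ punctures, and its complexity $\xi=3g-3+n$ is at least $1$. The {\WP} metric on the {\TS} $\mathcal T$ of $S$ is incomplete and negatively curved, and its completion $X$ is a CAT(0) space. When $\xi>1$ the curvature is not bounded away from zero. Huang (\cite{H}) exhibited asymptotically flat planes, spanned by deformations in different parts of a degenerating surface, and Wolpert (\cite{W2}) classified such planes using the product structure of the frontier. We ask what this asymptotic flatness does to geodesics of infinite length.

Brock, Masur and Minsky (\cite{BMM}) attached an ending lamination to every {\WP} ray, and proved that it determines the asymptote class of a recurrent ray. They conjectured that ending laminations, or a modification of them, parametrize the whole visual boundary (see the introduction of \cite{Mo}). Modami (\cite{Mo}) extended their theorem to rays with narrow end invariants and bounded annular coefficients, and Brock and Masur (\cite{BrM}) described the boundary when $\xi=3$. Every minimal filling lamination is the ending lamination of some ray (see \cite{BMo}). Some modification is needed, since \cite{BMM} reports examples, due to Brock, of distinct rays with the same basepoint and the same filling ending lamination.

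Our goal is to find the missing invariants and to parametrize the boundary for every surface. Fix a basepoint $\bp\in\mathcal T$. A \emph{ray} will mean a geodesic $x:[0,\infty)\to X$ with $x(0)=\bp$ and constant speed $|x|\ge0$. Each asymptote class contains exactly one ray of unit speed. We put
\[
(sx)(t)=x(st),\qquad d_\infty(x,y)=\lim_{t\to\infty}d(x(t),y(t))/t .
\]
Let $\EL(S)$ be the set of minimal filling laminations that carry a transverse measure. For $\lambda\in\EL(S)$, let $K_\lambda$ consist of the constant ray and all rays with ending lamination $\lambda$.

\begin{theorem}\label{main}
For every $\lambda\in\EL(S)$ there are an integer $k=k(\lambda)$, with $1\le k\le\max\{1,\lfloor\xi/2\rfloor\}$, and constants $c_{ij}\ge0$ with the following properties.
\begin{itemize}
\item[(i)] The cone
\begin{equation}\label{cone}
\Gamma(\lambda)=\{a\in\R^k_{\ge0}:\ a_i\ge c_{ij}a_j\ \text{ for all } i\ne j\}
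\end{equation}
has nonempty interior, and there is an isometry from $(K_\lambda,d_\infty)$ onto $\Gamma(\lambda)\subset\R^k$ that commutes with scaling. Hence the asymptote classes with ending lamination $\lambda$ form, in the Tits angle metric, a convex spherical polytope of dimension $k-1$.
\item[(ii)] Let $x$ correspond to an interior point $a$, and suppose that the coordinate box with opposite corners $a$ and $(1+\eps)a$ lies in $\Gamma(\lambda)$. Then $x(t)$ and $x((1+\eps)t)$ lie within $o(t)$ of two points of a stratum of $X$, depending on $t$. Its factors can be grouped as $E_1\times\dots\times E_k\times E_0$ so that the two points agree in $E_0$ and are at distance $\eps a_it+o(t)$ in $E_i$.
\end{itemize}
\end{theorem}

In other words, the missing invariants are speeds. An interior ray moves in $k$ disjoint subsurfaces at once. If $k\ge2$ these subsurfaces keep changing, but the $k$ speeds persist, and together with $\lambda$ they determine the ray.

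The rest of the boundary is built from the same pieces. A \emph{boundary datum} is a set of pairwise disjoint connected subsurfaces $Y_1,\dots,Y_s$ of positive complexity, with laminations $\lambda_i\in\EL(Y_i)$ and nonzero vectors $a^i\in\Gamma(\lambda_i)$ such that $\sum|a^i|^2=1$. We allow $s=1$ and $Y_1=S$. A datum defines a unit speed geodesic in the stratum where all the $\partial Y_i$ are pinched: its component in the factor of $Y_i$ is the ray $a^i$, and its other components are constant.

\begin{theorem}\label{boundary}
This construction is a bijection from the set of boundary data onto the set of asymptote classes of infinite {\WP} rays.
\end{theorem}

Maximal geodesics of finite length from $\bp$ correspond to the noded surfaces, so theorem \ref{boundary} describes every direction at $\bp$. We also show that neither the dimension bound nor the class of cones in theorem \ref{main} can be improved.

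\begin{theorem}\label{real}
Let $k=\lfloor\xi/2\rfloor\ge2$, and let $\Gamma\subset\R^k$ be any cone of the form \eqref{cone} with nonempty interior. Then there is a uniquely ergodic $\lambda\in\EL(S)$ such that $K_\lambda$ is isometric to $\Gamma$, compatibly with scaling.
\end{theorem}

Thus transverse measures on $\lambda$ cannot supply the missing invariants. For example, when $\xi=4$ the rays with a given uniquely ergodic ending lamination can form an arc of any length in $(0,\pi/2]$. We do not give a formula for the $c_{ij}$ in terms of subsurface coefficients.

The main idea is that two rays with the same ending lamination have a pointwise minimum and a pointwise maximum, and that these are again rays up to a sublinear error. Comparing two minimizers with their minimum and maximum is a device from Aubry-Mather theory (\cite{Ba}). The order comes from Petyt's cubical model of $X$ (\cite{P}). For CAT(0) cube complexes, Fern\'os, Futer and Hagen (\cite{FFH}) study convex subsets of the Tits boundary attached to Roller classes, and staircases are their basic examples. Arcs of rays with a common itinerary appear in the work of Croke and Kleiner (\cite{CK}) on graph manifolds. The Tits metric is not a quasi-isometry invariant, so such results do not pass through the cubical model; we work with the {\WP} metric itself. Our examples use chains of product regions, as in \cite{BDM} and \cite{BrM}.

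The paper is organized as follows. Section 2 contains the background. In section 3 we compare {\WP} geodesics with cubical intervals. In section 4 we attach a lattice to each lamination and show that it carries the corresponding rays. In section 5 we prove that the rays themselves form a lattice, and deduce theorems \ref{main} and \ref{boundary}. Section 6 proves theorem \ref{real}.

\section{{\TS} and Subsurface Projections}

This section lists the known results that we use. The letter $C$ denotes a constant that may change from line to line, and \emph{near} means within distance $C$. Unless we say otherwise, constants depend only on $S$ and on the choices fixed in this section.

\subsection{The {\WP} Completion}

A \emph{domain} is a component of the complement of a multicurve, other than a pair of pants; $S$ itself is a domain. For a domain $Y$, let $X_Y$ be the completed {\TS} of $Y$, with boundary curves regarded as punctures. For a multicurve $\sigma$, the \emph{stratum} $X_\sigma\subset X$ consists of the surfaces on which all curves of $\sigma$ are pinched. It is \emph{proper} if $\sigma\neq\emptyset$.

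The following facts are in \cite{Mas}, \cite{DW} and \cite{W1}. The space $X$ is complete and CAT(0). Each $X_\sigma$ is closed, convex, and isometric to the product of the $X_Y$ over the domains $Y$ that are components of $S\setminus\sigma$. A geodesic starting in $\mathcal T$ can leave $\mathcal T$ only at its final endpoint. The Dehn twist $\tw_\alpha$ is an isometry with fixed set $X_\alpha$, and a pseudo-Anosov class translates along an axis.

We write $[p,q]$ for the geodesic from $p$ to $q$. The distance between two geodesics is a convex function. If $z$ lies a fraction $s$ of the way along $[p,q]$, then
\begin{equation}\label{cat}
d(y,z)^2\le(1-s)\,d(y,p)^2+s\,d(y,q)^2-s(1-s)\,d(p,q)^2 .
\end{equation}
The set of all rays, with the metric $d_\infty$, is the Euclidean cone over the boundary with its angle metric. It is a complete CAT(0) space (\cite{BH}, chapters II.3 and II.9).

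\subsection{Subsurface Projections}

A curve \emph{cuts} a domain if it cannot be isotoped off that domain. Two domains are disjoint, nested or \emph{overlapping}, and $\partial U$ cuts $W$ exactly when $U$ overlaps $W$ or $U\subsetneq W$. The subsurface filled by a family of domains is filled by a finite subfamily. A family that does not split into two mutually disjoint subfamilies fills a domain $Z$, and every curve cutting $Z$ cuts a member of the family.

The curve graphs $\CC(Y)$ are uniformly hyperbolic (\cite{MM1}). For $x\in X$, let $\pi_Y(x)\in\CC(Y)$ be the projection of a Bers pants decomposition of $x$ that contains the pinched curves. Put $d_Y(x,y)=d_{\CC(Y)}(\pi_Yx,\pi_Yy)$. We use the following facts from \cite{MM2}, \cite{Br}, \cite{Be} and \cite{BM1}.
\begin{itemize}
\item[(P1)] The maps $\pi_Y$ are uniformly coarsely Lipschitz. If $x\in X_\sigma$ and $\sigma$ cuts $Y$, then $\pi_Yx$ is near $\pi_Y\sigma$. If $\sigma$ does not cut $Y$, then $\pi_Yx$ is near the projection of the corresponding component of $x$.
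\item[(P2)] For each large $A$, the distance $d(x,y)$ is comparable, up to multiplicative and additive constants depending on $A$, to the sum of those $d_Y(x,y)$ that are at least $A$.
\item[(P3)] There is a coarsely Lipschitz map $\pr_\sigma:X\to X_\sigma$ with $d_Y(x,\pr_\sigma x)\le C$ for every $Y$ not cut by $\sigma$. Hence a uniform bound on $d_W(x,\sigma)$, over all $W$ cut by $\sigma$, bounds $d(x,X_\sigma)$.
\item[(P4)] If $U$ and $W$ overlap, then $\min\{d_U(x,\partial W),d_W(x,\partial U)\}\le C$. There is $A_0$ such that, if $U\subsetneq W$ and $d_U(x,y)\ge A_0$, then every geodesic from $\pi_Wx$ to $\pi_Wy$ has a vertex that does not cut $U$.
\end{itemize}
After increasing $A_0$, (P4) gives:
\begin{equation}\label{cons}
\begin{minipage}{0.82\textwidth}
if $\partial U$ cuts $W$ and $d_U(x,y)\ge A_0$, then $\pi_W(\partial U)$ is near every geodesic from $\pi_Wx$ to $\pi_Wy$.
\end{minipage}
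\end{equation}
It also shows that if $\pi_Wx_j$ converges to a point of $\partial\CC(W)$ and $U\subsetneq W$, then $d_U(x_j,x_l)<A_0$ for all large $j$ and $l$.

Klarreich (\cite{K}) identified $\partial\CC(S)$ with $\EL(S)$. A sequence of curves, or of measured laminations with supports in $\EL(S)$, converges to $\lambda$ exactly when all its projective accumulation points are supported on $\lambda$. The \emph{ending lamination} of a ray is the union of the curves whose lengths tend to zero along it and the supports of all projective limits of sequences of distinct Bers curves along it (\cite{BMM}).

\subsection{Medians and Half-spaces}

Any three points of $X$ have a coarse median $m(x,y,z)$, whose projection to every $\CC(Y)$ is near the center of the projected triangle (\cite{BM2}, \cite{Bo}). By (P1)--(P3), medians in a stratum are computed factor by factor, and $\pr_\sigma$ preserves medians, up to bounded error.

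By theorem C of \cite{P}, there are a CAT(0) cube complex of finite dimension $D$ and a quasi-isometry from its vertex set $Q$ to $X$ that preserves medians up to bounded error. We fix such a map and identify vertices with their images. We may assume that $\bp$ is a vertex. For $x\in X$, let $\bar x$ be a vertex near $x$.

Between vertices, $d$ always denotes the {\WP} distance and $\rho$ the number of separating hyperplanes. These are comparable up to multiplicative and additive constants. The interval $I(a,b)$ is the set of vertices $c$ with $m(a,b,c)=c$. For such $c$, the point $\pi_Yc$ is near every geodesic from $\pi_Ya$ to $\pi_Yb$. A subset of $Q$ is \emph{convex} if it contains the interval between any two of its points, and the \emph{gate} of a vertex in a convex set is its $\rho$-nearest point there.

Two half-spaces that contain one common vertex and miss another are nested or cross. By Dilworth's theorem, a family of $R$ such half-spaces contains a nested chain of length at least $R/D$.

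\section{Asymptotic Flatness I: Boxes and Geodesics}

We show in $\S3.1$ that products in $Q$ are Euclidean products in $X$. In $\S3.2$ and $\S3.3$ we combine this with induction on the complexity to compare geodesics with intervals.

\subsection{Boxes}

A \emph{$k$-box} is a family of vertices $b_v$, $v\in\{0,1\}^k$, for which there are disjoint sets of hyperplanes $B_1,\dots,B_k$ such that the hyperplanes separating $b_v$ from $b_w$ are those in $\bigcup_{v_i\ne w_i}B_i$. A \emph{rectangle} is a $2$-box.

\begin{lem}\label{box}
For every $k$-box there are a stratum with its factors grouped as $E_1\times\dots\times E_k\times E_0$, and points $p_i^0,p_i^1\in E_i$ and $p_0\in E_0$, such that
\[
d\big(b_v,(p_1^{v_1},\dots,p_k^{v_k},p_0)\big)\le C_k\qquad\text{for all }v .
\]
In particular, up to bounded error, parallel edges have equal length and diagonals obey the Pythagorean theorem. A rectangle whose sides are all sufficiently long is near a proper stratum.
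\end{lem}

\begin{proof}
Let $a,b,e,c$ be the vertices of a rectangle in cyclic order, and let $Y$ be a domain. Since $b,c\in I(a,e)$ and $a,e\in I(b,c)$, hyperbolicity shows that the pair $\{\pi_Yb,\pi_Yc\}$ is near the pair $\{\pi_Ya,\pi_Ye\}$. So one pair of parallel sides has bounded projections, and parallel sides have projections of the same length up to $C$.

Fix a large $A$. Let $\U_i$ be the set of domains in which the $i$-th edge at $b_0$ has projection of length at least $A$. Suppose that $U\in\U_i$ and $V\in\U_j$ with $i\ne j$, and let $ab$ and $ac$ be the corresponding edges. The sides $ac$ and $be$ have bounded projections to $U$ and long projections to $V$, so $U\neq V$. If $\partial V$ cut $U$, then \eqref{cons} would put $\pi_U(\partial V)$ near both $\pi_Ua$ and $\pi_Ub$, which is impossible. By symmetry, $U$ and $V$ are disjoint.

Divide $\U=\bigcup\U_i$ into the classes generated by the relation of not being disjoint. Each class lies in a single $\U_i$ and fills a domain, and these domains are disjoint. Let $\sigma$ be the union of their boundaries. Let $E_i$ be the product of the factors of $X_\sigma$ that come from $\U_i$, and let $E_0$ be the product of the remaining factors.

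Suppose that $\sigma$ cuts $W$. Then $W$ is not contained in any member of $\U$, so the whole box has bounded projection to $W$. Some curve in $W$ crosses $\sigma$, and therefore cuts some $U\in\U$. Thus $\partial U$ cuts $W$, and by \eqref{cons} the projection of the box is near $\pi_W(\partial U)$. This is near $\pi_W\sigma$, because $\partial U$ does not cross $\sigma$. By (P3), every $b_v$ is near $X_\sigma$.

An edge in direction $i$ has bounded projection to every domain lying in a factor other than $E_i$. By (P2), the components of its endpoints in those factors are near each other. This proves the lemma.
\end{proof}

\subsection{Geodesics and Intervals}

\begin{lem}\label{sqrt}
If $z\in[x,y]$ and $L=d(x,y)$, then $d(z,m(x,y,z))\le C(1+\sqrt L)$.
\end{lem}

\begin{proof}
We use induction on $\xi$. Geodesics and medians in a stratum are computed factor by factor, so the inductive hypothesis gives the lemma whenever $x$ and $y$ are near a common proper stratum.

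Let $h_1\supset\dots\supset h_N$ be a longest chain of half-spaces that contain $\bar z$ and miss $\bar x$ and $\bar y$. By Dilworth's theorem it suffices to prove $N\le C(1+\sqrt L)$. Fix a large constant $J$; we may assume $N\ge 10J$. Subdivide $[x,y]$ into at most $L+2$ steps of length at most $1$, with $z$ as a subdivision point. Let $v_0=\bar x,v_1,\dots$ be the corresponding vertices. Let $s_j$ and $s'_j$ be the first and the last index at which $v_s\in h_j$. Then $s_j$ is nondecreasing and $s_j'$ is nonincreasing in $j$. So there is $j\le N/2$ with
\[
(s_{j+J}-s_j)+(s'_j-s'_{j+J})\le C(1+L/N).
\]
Put $F=Q\setminus h_j$ and $F'=h_{j+J}$. The vertices $p=v_{s_j-1}$ and $q=v_{s'_j+1}$ lie in $F$, and within $\delta=C(1+L/N)$ of $F'$.

Let $b,e$ be the gates of $p,q$ in $F'$, and let $a,c$ be the gates of $b,e$ in $F$. Then $a\in I(p,b)$ and $c\in I(q,e)$, so $a$ and $c$ are within $C\delta$ of $p$ and $q$. The hyperplanes separating $a$ from $b$ are exactly those separating $F$ from $F'$, and the same holds for $c$ and $e$. Hence $a,b,e,c$ is a rectangle with $\rho(a,b)\ge J$.

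By lemma \ref{box}, either $a$ is near $c$, or both are near a common proper stratum. Since $d(a,c)\le C(1+L)$, in both cases $[a,c]$ lies within $C(1+\sqrt L)$ of $I(a,c)\subset F$. By convexity $z$ lies within $C\delta$ of $[a,c]$. But $\rho(\bar z,F)\ge N/2$. Therefore $N\le C(1+L/N+\sqrt L)$, which gives the claim.
\end{proof}

\subsection{A Pythagorean Inequality}

\begin{lem}\label{proj}
Let $\Pi:X\to X_\sigma$ be the nearest point projection, and let $L=d(x,X_\sigma)$. Then $d(\Pi x,\pr_\sigma x)\le C(1+\sqrt L)$.
\end{lem}

\begin{proof}
We use induction on $\xi$, and assume $\sigma\ne\emptyset$. Fix $A$ much larger than $A_0$. Move along $[x,\Pi x]$ in steps of length at most $1$. Stop at the first point $y$ for which $d_U(x,y)\ge A$ for some domain $U$ not cut by $\sigma$. If there is no such point, we are done by (P2). Otherwise $\pr_\sigma z$ is near $\pr_\sigma x$ for all $z\in[x,y]$.

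As $z$ runs along $[x,y]$, the point $z'=m(x,y,z)$ moves from $x$ to $y$ with bounded jumps. Choose $z$ so that $d_U(x,z')\ge A_0$ and $d_U(z',y)\ge A_0$. Let $W$ be cut by $\partial U$. By \eqref{cons}, $\pi_W(\partial U)$ is near a geodesic from $\pi_Wx$ to $\pi_Wz'$ and near one from $\pi_Wz'$ to $\pi_Wy$. Hence it is near $\pi_Wz'$. By (P3) and lemma \ref{sqrt}, $z$ lies within $C(1+\sqrt L)$ of a point $w$ of the proper stratum $X_{\partial U}$.

The Dehn twists about the curves of $\partial U$ preserve $X_\sigma$ and fix $w$. So they fix $\Pi w$, and $\Pi w\in X_{\partial U}$. Thus $\Pi w$ is the nearest point to $w$ in $X_\sigma\cap X_{\partial U}$, which is found factor by factor in $X_{\partial U}$. By induction, $d(\Pi w,\pr_\sigma w)\le C(1+\sqrt L)$. The lemma follows, since $\Pi z=\Pi x$, the map $\Pi$ is $1$-Lipschitz, and $\pr_\sigma$ is coarsely Lipschitz.
\end{proof}

\begin{lem}\label{pyth}
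Let $b\in I(a,c)$ and $d(a,c)\le T$, where $T\ge1$. Then
\[
d(a,b)^2+d(b,c)^2\le d(a,c)^2+CT^{7/4}.
\]
\end{lem}

\begin{proof}
We first prove, by induction on $\xi$, that
\begin{equation}\label{mon}
d(a,b)\le d(a,c)+C\sqrt T .
\end{equation}
Equivalently, \eqref{mon} holds for all $a,c\in X$ and every coarse median $b=m(a,c,\cdot)$. In this form it passes from factors to products.

For $z\in[a,c]$ put $z'=m(a,c,\bar z)$ and $u=m(a,b,z')$. The vertices $u$, $b$, $m(c,b,z')$, $z'$ form a rectangle. Move $z$ from $a$ in steps of length at most $1$, and stop when $\rho(u,z')$ first exceeds a large constant $J$. If this never happens, then $b$ is near $c$ and we are done. Otherwise $d(u,z)\le C\sqrt T$ by lemma \ref{sqrt}. So it is enough to prove $d(u,b)\le d(u,c)+C\sqrt T$.

By lemma \ref{box}, we may assume that $u$ and $b$ are near a proper stratum $X_\sigma$. Since $b\in I(u,c)$, the point $\pr_\sigma b$ is near $m(\pr_\sigma u,\pr_\sigma c,\pr_\sigma b)$. Induction and lemma \ref{proj} give
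\[
d(u,b)\le d(\pr_\sigma u,\pr_\sigma c)+C\sqrt T\le d(\Pi u,\Pi c)+C\sqrt T\le d(u,c)+C\sqrt T .
\]
This proves \eqref{mon}.

Now let $z$ lie a fraction $s=T^{-1/4}$ of the way along $[b,c]$. It is within $C\sqrt T$ of a vertex $z'\in I(b,c)$, and $b\in I(a,z')$. So \eqref{mon} gives $d(a,z)^2\ge d(a,b)^2-CT^{3/2}$. Inserting this in \eqref{cat} and dividing by $s$, we obtain
\[
d(a,b)^2+(1-s)\,d(b,c)^2\le d(a,c)^2+CT^{7/4}.
\]
Since $s\,d(b,c)^2\le CT^{7/4}$, the proof is complete.
\end{proof}

\section{Ending Laminations}

In $\S4.1$ we show that a ray either follows a proper stratum or converges to a point of $\EL(S)$. In $\S4.2$ we describe $K_\lambda$ as the set of rays that follow a certain convex subset of $Q$.

\subsection{The Half-spaces of a Ray}

Let $\mathcal H$ be the set of half-spaces that miss $\bp$. Call $\W\subset\mathcal H$ \emph{admissible} if its members intersect pairwise, and every member of $\mathcal H$ that contains a member of $\W$ lies in $\W$. We identify a vertex with the set of members of $\mathcal H$ that contain it. The vertices are then exactly the finite admissible sets. We write $a\le b$ for inclusion; this means $a\in I(\bp,b)$.

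For admissible $\W$, let $H(\W)$ be the set of vertices contained in $\W$. It is convex, and it is a distributive lattice, with $\wedge$ and $\vee$ given by intersection and union. A vertex of $H(\W)$ has at most $D$ larger neighbors in $H(\W)$, because the corresponding hyperplanes cross. So bounded subsets of $H(\W)$ are finite. An infinite $\W$ is the union of an increasing sequence of vertices $c_n$, and $d(\bp,c_n)\to\infty$.

Let $H\ni\bp$ be convex, let $r$ be a unit speed geodesic from $\bp$, and put $f(t)=d(r(t),H)$. We claim that
\begin{equation}\label{slope}
\frac{f(t)}t\le\frac{f(T)}T+\frac C{\sqrt t}\qquad(1\le t\le T),
\end{equation}
with $C$ independent of $H$. For $T\le2t$, compare $r$ with the geodesic from $\bp$ to an almost nearest vertex of $H$ to $r(T)$, using convexity and lemma \ref{sqrt}. The general case follows by iterating over dyadic intervals, because the errors form a geometric series.

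Let $r$ be a unit speed ray and let $h\in\mathcal H$. By \eqref{slope}, the limit $v_h=\lim d(r(t),Q\setminus h)/t$ exists, and
\begin{equation}\label{depth}
d(r(t),Q\setminus h)\le v_ht+C\sqrt t\qquad(t\ge1).
\end{equation}
The set $\W(r)=\{h:v_h>0\}$ is admissible; put $H(r)=H(\W(r))$. By \eqref{depth}, a chain of half-spaces in $\overline{r(t)}\setminus\W(r)$ has length at most $C\sqrt t$. Dilworth's theorem gives
\begin{equation}\label{near}
d(r(t),H(r))\le C\sqrt t\qquad(t\ge1).
\end{equation}
In particular $\W(r)$ is infinite.

The next lemma is a standard consequence of \cite{MM2}.

\begin{lem}\label{unb}
If $\W$ is infinite, then $\pi_Y(H(\W))$ is unbounded for some domain $Y$.
\end{lem}

\begin{proof}
Suppose not, and let $c_n$ exhaust $\W$. We have $d_U(\bp,c_n)\le d_U(\bp,c_l)+C$ for $n\le l$. So by (P2) there are infinitely many domains $U$ with $d_U(\bp,c_n)\ge A_0$ for all large $n$. Let $V$ be a minimal domain that contains infinitely many of them.

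The geodesics in $\CC(V)$ from $\pi_V\bp$ to $\pi_Vc_n$ have bounded length. List their vertices, with repetitions, as $\alpha_{n,0},\dots,\alpha_{n,N}$, and fix a nonprincipal ultrafilter. By (P4), each of our domains $U\subsetneq V$ has an index $i$ such that $\alpha_{n,i}$ does not cut $U$ for almost all $n$. Infinitely many $U$ have the same index. Any finitely many of these are missed by a common curve of $V$, hence all of them are. So infinitely many lie in a proper subdomain of $V$, contrary to minimality.
\end{proof}

\begin{pro}\label{dich}
Let $r$ be a unit speed ray, and let $c_n$ exhaust $\W(r)$. Exactly one of the following holds.
\begin{itemize}
\item[(a)] The ray stays within bounded distance of a proper stratum.
\item[(b)] The sequence $\pi_Sc_n$ converges to some $\lambda\in\EL(S)$, and $\pi_Sp(t)\to\lambda$ for every path $p$ with $d(p(t),r(t))=o(t)$.
\end{itemize}
In case (b) the ending lamination of $r$ is $\lambda$. In case (a) it does not belong to $\EL(S)$.
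\end{pro}

\begin{proof}
In case (a) the set $\pi_S(r)$ is bounded, so the cases are exclusive. The last two assertions follow from Klarreich's theorem.

Suppose that $\pi_Sc_n$ is unbounded. For $n\le l$, the point $\pi_Sc_n$ is near a geodesic from $\pi_S\bp$ to $\pi_Sc_l$, so the sequence converges to some $\lambda$. Every member of $\W(r)$ contains $\overline{p(t)}$ for large $t$. Hence $c_n\le\overline{p(t)}$ for fixed $n$ and large $t$, and (b) follows.

Otherwise, by lemma \ref{unb}, $\pi_Yc_n$ is unbounded for some $Y\ne S$. Let $a\in H(r)$, and let $W$ be cut by $\partial Y$. Choose $n$ with $a\le c_n$ and $d_Y(a,c_n)\ge A_0$. By \eqref{cons}, $\pi_W(\partial Y)$ is near a geodesic from $\pi_Wa$ to $\pi_Wc_n$. Therefore $d_W(a,\partial Y)\le d_W(\bp,\partial Y)+C$, which is bounded independently of $a$ and $W$. By (P3), $H(r)$ is within bounded distance of $X_{\partial Y}$. By \eqref{near}, the convex function $d(r(t),X_{\partial Y})$ is $O(\sqrt t)$, hence bounded.
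\end{proof}

\subsection{The Hull of a Lamination}

Fix $\lambda\in\EL(S)$, vertices $w_j$ with $\pi_Sw_j\to\lambda$, and a nonprincipal ultrafilter. Let $\W_\lambda$ be the set of $h\in\mathcal H$ that contain $w_j$ for almost all $j$. This set is admissible, and we put $H_\lambda=H(\W_\lambda)$.

\begin{lem}\label{hull}
\begin{itemize}
\item[(a)] If a unit speed ray $r$ lies in $K_\lambda$, then $d(r(t),H_\lambda)\le C\sqrt t$ for $t\ge1$. Conversely, if $d(r(t),H_\lambda)=o(t)$, then $r\in K_\lambda$.
\item[(b)] Let $z_n:[0,T_n]\to X$ be geodesics of bounded constant speeds from $\bp$ to points of $H_\lambda$, with $T_n\to\infty$. Then a subsequence converges pointwise to a ray in $K_\lambda$.
\item[(c)] The space $K_\lambda$ is complete and contains a nonconstant ray.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $c_n$ exhaust $\W(r)$. Suppose that $r\in K_\lambda$, so that $\pi_Sc_n\to\lambda$. By \eqref{near} it suffices to prove $\W(r)\subset\W_\lambda$.

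Fix $n$. For large $j$ and $l$, the median $m(\bp,c_n,w_j)$ is near $m(\bp,c_n,c_l)=c_n$, with a constant independent of $n$. To see this, compare projections and use (P2). If $d_U(\bp,c_n)<A_0$, both medians project near $\pi_Uc_n$. Among the finitely many other domains, the proper ones satisfy $d_U(w_j,c_l)<A_0$ by (P4). For $U=S$, use hyperbolicity and the fact that both sequences converge to $\lambda$.

Now let $h\in\W(r)$. By \eqref{near}, $\rho(c_n,Q\setminus h)\to\infty$. Taking first $n$ and then $j$ large, we get $m(\bp,c_n,w_j)\in h$, and so $w_j\in h$. Thus $h\in\W_\lambda$.

Conversely, suppose that $d(r(t),H_\lambda)=o(t)$. If $h\in\mathcal H\setminus\W_\lambda$, then $h$ misses $H_\lambda$, so $v_h=0$. Hence $H(r)\subset H_\lambda$, and each $c_n$ lies in $I(\bp,w_j)$ for almost all $j$. For $Y\ne S$ the sequence $\pi_Yw_j$ is bounded, so $\pi_Yc_n$ is bounded too. By lemma \ref{unb}, $\pi_Sc_n$ is unbounded, and it must converge to $\lambda$. Proposition \ref{dich} gives $r\in K_\lambda$.

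(b) We may assume that the speeds converge. If the limit is zero, there is nothing to prove. Otherwise we may rescale to unit speed. By \eqref{slope}, $d(z_n(T),H_\lambda)\le C\sqrt T$ for $T\ge1$. Bounded subsets of $H_\lambda$ are finite. So we can pass to a subsequence along which, for each integer $T$, we have $d(z_n(T),z_l(T))\le C\sqrt T$ for all large $n$ and $l$. By convexity, $d(z_n(t),z_l(t))\le Ct/\sqrt T$ for $t\le T$. Hence $z_n(t)$ is a Cauchy sequence for each $t$, and the limit ray lies in $K_\lambda$ by (a).

(c) By (a), $K_\lambda$ is closed in the space of all rays. For fixed $l$, the vertex $m(\bp,w_l,w_j)$ takes finitely many values, so for almost all $j$ it equals a fixed $y_l\in H_\lambda$. Since $\pi_Sw_j\to\lambda$, we have $d_S(\bp,y_l)\to\infty$. Apply (b) to the unit speed geodesics $[\bp,y_l]$.
\end{proof}

\section{Asymptotic Flatness II: The Cone of Rays}

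Fix $\lambda$, and write $H=H_\lambda$ and $K=K_\lambda$. In $\S5.1$ we show that geodesics from $\bp$ almost preserve the order of $H$. The errors are smaller than the length by a power, so they can be summed over all scales. In $\S5.2$ we deduce that $K$ is a lattice, and in $\S5.3$ we identify this lattice.

\subsection{Comparison of Geodesics}

\begin{pro}\label{sort}
Let $a\le b$ and $a'\le b'$ in $H$, with $d(a,b)\le T$ and $d(a',b')\le T$, where $T\ge1$. Then
\[
d(a\wedge a',b\wedge b')^2+d(a\vee a',b\vee b')^2\le d(a,b)^2+d(a',b')^2+CT^{19/10}.
\]
\end{pro}

\begin{proof}
Give $X\times X$ the product metric, and put $\Sigma(a,a')=(a\wedge a',a\vee a')$. We shall show that $\Sigma$ increases the distance $\Phi$ from $(a,a')$ to $(b,b')$ by at most $CT^{9/10}$.

\emph{One step.} Let $u\le v$ and $u'\le v'$, with $d(u,v)$ and $d(u',v')$ at most $\ell$, where $\ell\ge1$. Put $B=v\setminus u$, $B'=v'\setminus u'$ and $B_0=B\cap B'$. We claim that
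\begin{equation}\label{step}
d\big(\Sigma(u,u'),\Sigma(v,v')\big)\le d\big((u,u'),(v,v')\big)+C(\ell^{7/8}+\#B_0).
\end{equation}
The set $B$ is the disjoint union of $B_1=B\cap u'$, $B_0$ and $B_2=B\setminus v'$. Both $u\cup B_1=u\vee(v\wedge u')$ and $u\cup B_1\cup B_0=u\vee(v\wedge v')$ are vertices. Put $\beta_1=d(u,u\cup B_1)$ and $\beta_2=d(u\cup B_1\cup B_0,v)$. Lemma \ref{pyth} gives
\[
(\beta_1^2+\beta_2^2)^{1/2}\le d(u,v)+C(\ell^{7/8}+\#B_0).
\]
Define $B_1',B_2',\beta_1',\beta_2'$ symmetrically.

Two ordered pairs of vertices with the same difference set are parallel sides of a rectangle, so their lengths agree up to $C$. The vertices $v\wedge u'$ and $u\wedge v'$ are obtained from their meet $u\wedge u'$ by adding $B_1$ and $B_1'$, and their join differs from $v\wedge v'$ by $B_0$. Lemma \ref{box} therefore gives
\[
d(u\wedge u',v\wedge v')\le(\beta_1^2+\beta_1'^2)^{1/2}+C(1+\#B_0).
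\]
Likewise $u\vee v'$ and $v\vee u'$ are obtained from their join $v\vee v'$ by removing $B_2$ and $B_2'$, and their meet differs from $u\vee u'$ by $B_0$. So
\[
d(u\vee u',v\vee v')\le(\beta_2^2+\beta_2'^2)^{1/2}+C(1+\#B_0).
\]
These inequalities prove \eqref{step}.

\emph{Subdivision.} Put $N=\lceil T^{1/5}\rceil$ and $M=\lceil T^{1/10}\rceil$. Divide $[a,b]$ into $N$ equal parts. By lemma \ref{sqrt}, the division points are within $C\sqrt T$ of vertices $q_0=a,q_1,\dots,q_N=b$ of $I(a,b)$. By the same lemma, $q_j$ is within $C\sqrt T$ of $I(a,q_i)$ for $j<i$. So $a_i=q_0\vee\dots\vee q_i$ is within $CN\sqrt T$ of $q_i$. We obtain a sequence $a=a_0\le\dots\le a_N=b$ with
\[
d(a_{i-1},a_i)\le d(a,b)/N+CN\sqrt T .
\]
Construct $a_i'$ in the same way, and extend both sequences to all integers as constant sequences at each end.

For $1\le s\le M$, consider the path $(a_i,a'_{i+s})$, $-M\le i\le N$, from $(a,a')$ to $(b,b')$. A given half-space lies in the set $B_0$ of some step for at most one value of $s$. So there is an $s$ for which these sets have at most $CT/M$ elements in total. Summing \eqref{step} along that path, with $\ell=CT/N$, gives
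\begin{align*}
d\big(\Sigma(a,a'),\Sigma(b,b')\big)
&\le\Big(1+\frac MN\Big)\Phi+CN^2\sqrt T+CN\Big(\frac TN\Big)^{7/8}+\frac{CT}M\\
&\le\Phi+CT^{9/10}.\qedhere
\end{align*}
\end{proof}

For $p,q\in X$, put $\Delta(p,q)=\inf\{d(p,a)+d(q,b):\ a\le b\text{ in }H\}$.

\begin{lem}\label{comp}
Let $x$ and $y$ be geodesics from $\bp$ with constant speeds at most $V$. For $1\le t\le T$,
\[
\frac{\Delta(x(t),y(t))}t\le\frac{\Delta(x(T),y(T))}T+C_V\,t^{-1/20}.
\]
\end{lem}

\begin{proof}
As for \eqref{slope}, it suffices to treat $T\le2t$. Constants in this proof depend on $V$. Choose $p\le p'$ that realize $\Delta(x(T),y(T))$ up to $1$; they lie within $CT$ of $\bp$. Let $z$ and $z'$ lie a fraction $s=t/T$ of the way along $[\bp,p]$ and $[\bp,p']$. By convexity it suffices to prove $\Delta(z,z')\le CT^{19/20}$.

By lemma \ref{sqrt} there are vertices $q\le p$ and $q'\le p'$ within $C\sqrt T$ of $z$ and $z'$. Put
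\[
F(w)=(1-s)\,d(\bp,w)^2+s\,d(w,p)^2-s(1-s)\,d(\bp,p)^2,
\]
and define $F'$ in the same way using $p'$. By \eqref{cat}, $F(w)\ge d(w,z)^2$ and $F'\ge0$. Since $F(z)=F'(z')=0$, we have $F(q)+F'(q')\le CT^{3/2}$.

Apply proposition \ref{sort} to the pairs $\bp\le q$ and $\bp\le q'$, and then to the pairs $q\le p$ and $q'\le p'$. Adding the results with weights $1-s$ and $s$ gives
\[
F(q\wedge q')+F'(q\vee q')\le F(q)+F'(q')+CT^{19/10}\le CT^{19/10}.
\]
So $d(z,q\wedge q')\le CT^{19/20}$. Since $q\wedge q'\le q'$, the lemma follows.
\end{proof}

\subsection{The Lattice of Rays}

For $x\in K$, let $x^*(t)$ be a vertex of $H$ nearest to $x(t)$. It is at distance $O(\sqrt t)$ from $x(t)$.

\begin{pro}\label{lat}
For $x,y\in K$, there are rays $x\wedge y$ and $x\vee y$ in $K$ that lie within $o(t)$ of $x^*(t)\wedge y^*(t)$ and $x^*(t)\vee y^*(t)$, respectively.
\end{pro}

\begin{proof}
Put $\mu(t)=x^*(t)\wedge y^*(t)$ and $R=\liminf d(\mu(t),x(t))/t$. Choose times $T_n\to\infty$ that realize this lower limit. Let $z_n:[0,T_n]\to X$ be the geodesic from $\bp$ to $\mu(T_n)$. By lemma \ref{hull}, we may assume that $z_n$ converges to some $z\in K$. Convexity gives $d(z(t),x(t))\le Rt$.

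We have $\Delta(z_n(T_n),x(T_n))=O(\sqrt{T_n})$. So lemma \ref{comp} gives $\Delta(z(t),x(t))=O(t^{19/20})$, and the same holds with $y$ in place of $x$. Hence $z^*(t)\wedge\mu(t)$ is within $o(t)$ of $z(t)$. Lemma \ref{pyth}, applied to $z^*\wedge\mu\le\mu\le x^*$, gives
\[
d(z(t),\mu(t))^2+d(\mu(t),x(t))^2\le R^2t^2+o(t^2).
\]
The second term on the left is at least $R^2t^2-o(t^2)$. So $d(z(t),\mu(t))=o(t)$, and we take $x\wedge y=z$. For the join, reverse all inequalities between vertices.
\end{proof}

Two rays at distance $o(t)$ are equal, so these operations are well defined. They make $K$ a distributive lattice whose least element is the constant ray $0$. We record four properties.
\begin{itemize}
\item[(K1)] The operations are Lipschitz and commute with scaling, and $sx\le x$ for $0\le s\le1$.
\item[(K2)] If $x\le y\le z$, then $d_\infty(x,y)^2+d_\infty(y,z)^2\le d_\infty(x,z)^2$.
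\item[(K3)] We have $|x_1\vee\dots\vee x_l|\le C\max|x_i|$, with $C$ independent of $l$.
\item[(K4)] Let $y\le y_1,\dots,y_k$, with $y_i\wedge y_j=y$ for $i\ne j$. For $v\in\{0,1\}^k$ put $y_v=y\vee\bigvee_{v_i=1}y_i$. Then $d_\infty(y_v,y_w)^2=\sum_{v_i\ne w_i}d_\infty(y,y_i)^2$. If $y_i\ne y$ for all $i$, then $k\le\xi$.
\end{itemize}
The first part of (K1) is inherited from $H$, and the second follows from lemma \ref{sqrt}. Property (K2) follows from lemma \ref{pyth}. For (K3), a chain of half-spaces in $\bigcup x_i^*(t)$ lies in a single $x_i^*(t)$, so Dilworth's theorem applies. For (K4), put
\begin{equation}\label{lift}
b=y^*(t)\vee\bigvee_{i\ne j}\big(y_i^*(t)\wedge y_j^*(t)\big),\qquad b_i=b\vee y_i^*(t).
\end{equation}
Then $b_i\wedge b_j=b$ for $i\neq j$. So the joins of these vertices form a $k$-box, whose vertices are within $o(t)$ of the points $y_v(t)$. Now apply lemma \ref{box}, and note that a stratum has at most $\xi$ nontrivial factors.

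\subsection{Proof of Theorem \ref{main}}

We construct the coordinates from the order, and then compute the metric.

\emph{Step 1: coordinates.} The finite joins of elements of the unit ball of $K$ form an increasing net, which is bounded by (K3). For $y\le z$, (K2) gives $d_\infty(y,z)^2\le|z|^2-|y|^2$, so the net is Cauchy. Its limit $e\in K$ satisfies $x\le|x|\,e$ for all $x\in K$.

A \emph{coordinate} is a map $u:K\to[0,\infty)$ that preserves $\wedge$, $\vee$ and scaling, with $u(e)=1$. We claim that if $x\not\le y$, then $u(x)>u(y)$ for some coordinate $u$.

By continuity there is $\eps>0$ with $x\not\le(1+\eps)y\vee\eps e$. By the prime filter theorem for distributive lattices, there is a prime filter $\mathcal F$ that contains $x$ and contains neither $(1+\eps)y$ nor $\eps e$. Put
\[
u(z)=\sup\{s>0:\ s^{-1}z\in\mathcal F\},\qquad\sup\emptyset=0 .
\]
This map preserves $\wedge$, $\vee$ and scaling. It is finite, because $u(z)\le|z|\,u(e)\le|z|/\eps$. Also $u(x)\ge1>u(y)$. Dividing by $u(e)$ proves the claim.

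\emph{Step 2: the image.} Let $u_1,\dots,u_k$ be distinct coordinates, and let $\Gamma\subset\R^k_{\ge0}$ be the image of $K$. It is a sublattice, invariant under scaling. If $k=1$ it is $\R_{\ge0}$; suppose that $k\ge2$.

The projection $\Gamma_{ij}$ of $\Gamma$ to the $(i,j)$-plane is a convex sector. Indeed, if $p$ and $q$ belong to it, then the points $sp\vee s'q$ fill the sector between them. It has nonempty interior, since it contains $(1,1)$ and a point off the diagonal.

A point $a$ whose projections lie in all the $\Gamma_{ij}$ belongs to $\Gamma$. This is the Baker-Pixley argument (\cite{BP}): if $p^{ij}\in\Gamma$ agrees with $a$ in places $i$ and $j$, then $a=\bigvee_i\bigwedge_{j\ne i}p^{ij}$. So $\Gamma$ is a convex cone. For each pair $i,j$, choose a point of $\Gamma$ that projects to the interior of $\Gamma_{ij}$. The sum of these points is interior to $\Gamma$.

Take a small coordinate box in the interior of $\Gamma$. Lift its least corner and the adjacent corners to $K$, and correct the lifts as in \eqref{lift}. Then (K4) gives $k\le\xi$. So there are only finitely many coordinates. From now on $u_1,\dots,u_k$ are all of them; by lemma \ref{hull}(c), $k\ge1$. By step 1, the map $u=(u_1,\dots,u_k):K\to\Gamma$ is a lattice isomorphism, and we use it to regard $d_\infty$ as a metric on $\Gamma$.

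The inverse of $u$ is continuous. Indeed, suppose that $|a_i-b_i|\le\eps^2\le1$ for all $i$. Then $a\le a\vee b\le(1+\eps)a\vee2\eps e$. By (K1) and (K2), $d_\infty(a,a\vee b)\le C\eps(1+\max a_i)\,|e|$, and likewise for $b$.

\emph{Step 3: the metric.} Let $a\le b$ in $\Gamma$ differ only in place $i$. If $a'\le b'$ is another such pair, with the same $i$-th entries, then (K4) shows that both pairs have the same length as the pair $a\wedge a'\le b\wedge b'$. By homogeneity, $d_\infty(a,b)=a_i\,\varphi_i(b_i/a_i)$ when $a_i>0$, for a function $\varphi_i$ whose domain includes an interval $(1,1+\eps)$.

Let $a$ range over a small ball in the interior of $\Gamma$, and let $\tau>1$ be close to $1$. By (K4),
\[
\sum_ia_i^2\,\varphi_i(\tau)^2=d_\infty(a,\tau a)^2=(\tau-1)^2\,d_\infty(0,a)^2 .
\]
The functions $a_i^2$ are linearly independent on the ball. So $\varphi_i(\tau)=\omega_i(\tau-1)$ for $\tau$ close to $1$, with constants $\omega_i>0$. Replace $u_i$ by $\omega_iu_i$. Then (K4) shows that $d_\infty$ is the Euclidean metric in a neighborhood of every interior point.

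Straight segments in the interior of $\Gamma$ are therefore local geodesics in the CAT(0) space of all rays, hence geodesics. So $d_\infty$ is Euclidean on the interior, and by continuity on all of $\Gamma$. Since $K$ is complete, $\Gamma$ is closed. It is thus cut out by the closures of the sectors $\Gamma_{ij}$, and has the form \eqref{cone}. This proves (i).

For (ii), apply \eqref{lift} and lemma \ref{box} to the box with opposite corners $a$ and $(1+\eps)a$.

\emph{Step 4: the dimension.} Let $k\ge2$, and take $x$ and $\eps$ as in (ii). Let $X_\sigma$ be the stratum at a large time $t$. It has at least $k$ nontrivial factors, so $\sigma$ has at least $k-1$ curves, and $\xi\ge2k-1$.

Suppose that equality holds. Then $S\setminus\sigma$ consists of exactly $k$ domains, each of complexity one. By (P2), the projections of $x(t)$ and $x((1+\eps)t)$ to these domains are at least $ct$ apart, for some $c>0$. Their projections to all other domains are $o(t)$ apart, uniformly. Changing $t$ by at most $1$ changes all these distances by a bounded amount. So the $k$ domains are independent of $t$ for large $t$. The convex function $d(x(t),X_\sigma)$ is then $o(t)$, hence bounded, which contradicts proposition \ref{dich}. Therefore $\xi\ge2k$, and theorem \ref{main} is proved. \qed

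\subsection{Proof of Theorem \ref{boundary}}

We prove surjectivity by induction on $\xi$. Let $r$ be a unit speed ray. In case (b) of proposition \ref{dich}, it is given by a datum with $Y_1=S$. In case (a), it is asymptotic to a geodesic in a proper stratum. The components of that geodesic have constant speeds, and we apply the inductive hypothesis to those that are nonconstant.

For injectivity, consider the geodesic defined by a datum. By (P1) and (P4), its projection to a domain is unbounded exactly when the domain is one of the $Y_i$. Its projection to $\CC(Y_i)$ converges to $\lambda_i$. So the asymptote class determines the $Y_i$ and the $\lambda_i$. Two geodesics in a product are asymptotic only if their components are, so the class also determines the vectors $a^i$. \qed

\section{Realization of Polytopes}

We now prove theorem \ref{real}. Fix $k=\lfloor\xi/2\rfloor\ge2$ and the cone $\Gamma$, with its constants $c_{ij}$. In $\S6.1$ we describe a finite model on the surface, in $\S6.2$ we construct rays from it, and in $\S6.3$ we show that there are no further rays with the same ending lamination.

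\subsection{The Model Case}

A \emph{configuration} is a $k$-tuple $(Y_1,\dots,Y_k)$ of disjoint domains of complexity one. A \emph{move} replaces one entry by a domain that overlaps it and is disjoint from the other entries. An \emph{$(i,j)$-pair} consists of two consecutive moves, replacing $Y_i$ by $Y_i'$ and then $Y_j$ by $Y_j'$, such that $Y_j'$ overlaps $Y_i$.

\begin{lem}\label{model}
There is a finite closed sequence of moves that contains an $(i,j)$-pair for all $i\ne j$, no two of them sharing a move, and such that every curve cuts one of the domains that occur.
\end{lem}

\begin{proof}
Cut $S$ along separating curves into $g$ one-holed tori, $k-g$ four-holed spheres, and one or two pairs of pants. The tori and four-holed spheres form a configuration. The dual graph is a tree in which the tori are leaves. Call one of the pairs of pants the \emph{gap}.

Suppose that the gap is adjacent to a planar piece. We may cut their union again, into a piece of the same type and a new gap that contains any two prescribed boundary components of the union. This is a move, or leaves the configuration unchanged. So the gap can travel through the tree toward any edge, carrying along one of its other edges.

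Given $i\ne j$, bring the gap next to $Y_i$, on the side facing $Y_j$. Then bring it next to $Y_j$, carrying along the edge to $Y_i$. Let $\delta$ be the curve between the gap and $Y_i$. Their union has complexity two. Choose a pure mapping class $\psi$ of this union with $\psi\delta\ne\delta$, so that $\psi\delta$ crosses $\delta$, and put $Y_i'=\psi Y_i$. The union $V$ of $Y_j$ and the new gap has $\psi\delta$ in its boundary, so $\delta$ cuts $V$. Let $Y_j'$ be the image of $Y_j$ under a high power of a pseudo-Anosov class of $V$. It overlaps $Y_j$, and its boundary crosses $\delta$. So we have an $(i,j)$-pair.

Suppose next that a curve $\alpha$ cuts no domain that can be reached by moves. After cutting the union of the two pairs of pants again, if necessary, we may assume that $\alpha$ is an edge of the tree. Bring the gap to this edge. Then $\alpha$ cuts a domain $V$ that is the union of some $Y_i$ with one or both pairs of pants. The image of $Y_i$ under a high power of a pseudo-Anosov class of $V$ is reached by a move and is cut by $\alpha$, a contradiction.

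So the reachable domains fill $S$, and finitely many of them do. Moves are reversible, so we can visit all the required configurations and return to the first.
\end{proof}

Repeat this closed sequence periodically. Let $(Y_{n,1},\dots,Y_{n,k})$ be the configuration after move $n$, and let $i(n)$ be the entry changed by that move. In each period, \emph{mark} the chosen $(i,j)$-pair whenever $c_{ij}>0$. Put $p_1=1$ and
\[
p_{n+1}=\begin{cases}p_n/c_{ij}&\text{if moves $n$ and $n+1$ form a marked $(i,j)$-pair,}\\ n\,p_n&\text{otherwise.}\end{cases}
\]
For $a$ in the interior of $\Gamma$, put $t_n=t_n(a)=p_n/a_{i(n)}$. For a marked pair, $t_{n+1}/t_n=a_i/(c_{ij}a_j)>1$. The other ratios tend to infinity. Hence there is $\kappa=\kappa(a)>1$ with $t_{n+1}\ge\kappa t_n$ for all large $n$.

\subsection{Construction of Rays}

For each of the finitely many domains $Y$ in the model, choose a curve $\gamma_Y$ in $Y$ and a mapping class $f_Y$ that is supported in $Y$ and pseudo-Anosov there. Let $\tau_Y$ be its translation length in $X_Y$, and put $f_Y^{[s]}=f_Y^{\lfloor s/\tau_Y\rfloor}$. Let $s_{n,i}=p_l$, where $l\le n$ is the last move that changed entry $i$; put $s_{n,i}=0$ if there is none.

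Fix any sequence $N=(N_n)$ of integers. Define $\phi_0=1$ and
\[
\phi_n=\phi_{n-1}\,f_Y^{[p_n-s_{n-1,i}]}\,\tw_{\gamma_Y}^{N_n},\qquad\text{where } i=i(n),\ Y=Y_{n-1,i}.
\]
For large $n$ and $t_n\le t<t_{n+1}$, put
\[
P_a(t)=\phi_n\prod_{i=1}^kf_{Y_{n,i}}^{[ta_i-s_{n,i}]}\cdot\bp .
\]
In this section constants may depend on the model and on $\Gamma$, and in estimates along a single path also on $a$. They do not depend on $N$, because all powers of a Dehn twist move a given point a bounded distance. For the same reason $P_a$ has bounded jumps at the times $t_n$.

\begin{lem}\label{path}
\begin{itemize}
\item[(a)] Let $t_n(a)\le t<t_{n+1}(a)$ and $t_n(a')\le t'<t_{n+1}(a')$. Then
\[
d(P_a(t),P_{a'}(t'))=|ta-t'a'|+O(1).
\]
The projections of the two points to $\phi_nY_{n,i}$ are at distance comparable to $|ta_i-t'a_i'|$, up to an additive constant. Their projections to every other domain are near each other. These constants are independent of $a$ and $a'$.
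\item[(b)] For large $t$ and $t\le t'\le\kappa t$, we have $d(P_a(t),P_a(t'))=|a|(t'-t)+O(\sqrt t)$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows by replacing $\bp$ with a point on the product of the axes of the $f_{Y_{n,i}}$, in the stratum where all the $\partial Y_{n,i}$ are pinched. Recall that a domain of complexity one has no proper subdomain.

For (b), we may assume $t_{n-1}\le t<t_n\le t'<t_{n+1}$. Put $i=i(n)$, $Y=Y_{n-1,i}$ and $Y'=Y_{n,i}$. Apply $\phi_n^{-1}$, and replace $\bp$ by a point of the stratum where the $\partial Y_{n,j}$ with $j\ne i$ are pinched. In the factor of $Y_{n,j}$ the two points are at distance $a_j(t'-t)+O(1)$.

They differ in only one other factor, that of the component $V$ containing $Y$ and $Y'$. There they have the form $u=\tw_{\gamma_Y}^{-N_n}f_Y^{-l}w$ and $v=f_{Y'}^{l'}w$, for a fixed point $w\in X_V$. Also
\[
d(u,w)=p_n-ta_i+O(1),\qquad d(w,v)=t'a_i-p_n+O(1).
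\]
So it suffices to show that $[u,v]$ passes within $O(\sqrt t)$ of $w$.

We have $d_W(u,w)\le C$ for $W\ne Y$, and $d_W(v,w)\le C$ for $W\ne Y'$. For $z\in[u,v]$, put $z'=m(u,v,z)$. Then $d_W(z',w)\le C$ for all $W\ne Y,Y'$. Since $Y$ and $Y'$ overlap, (P4) gives $\min\{d_Y(z',w),d_{Y'}(z',w)\}\le C$. The second distance is bounded at $z=u$, and the first is bounded at $z=v$. So both are bounded for some $z$. Then $z'$ is near $w$ by (P2), and lemma \ref{sqrt} finishes the proof.
\end{proof}

\begin{lem}\label{track}
There is a ray $x_a$ of speed $|a|$ with $d(x_a(t),P_a(t))\le Ct^{3/4}$ for large $t$. All the rays $x_a$ have the same ending lamination $\lambda(N)\in\EL(S)$. Moreover $x_{sa}=sx_a$ and $d_\infty(x_a,x_{a'})=|a-a'|$.
\end{lem}

\begin{proof}
Put $\theta_l=\kappa^{l/2}$ for $l\ge l_0$, with $l_0$ large. By lemma \ref{path}(b) and \eqref{cat}, the point $P_a(\theta_l)$ is within $C\theta_l^{3/4}$ of the point that divides $[P_a(\theta_{l-1}),P_a(\theta_{l+1})]$ in the ratio in which $\theta_l$ divides $[\theta_{l-1},\theta_{l+1}]$.

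Let $z_M:[\theta_{l_0},\theta_M]\to X$ be the geodesic with the same endpoints as $P_a$ on this interval. Put
\[
\delta_l=d(z_M(\theta_l),P_a(\theta_l)),\qquad\mu_l=\frac{\delta_{l+1}-\delta_l}{\theta_{l+1}-\theta_l}.
\]
By convexity, $\mu_l\ge\mu_{l-1}-C\theta_l^{-1/4}$. Since $\delta_l\ge0=\delta_M$, some $\mu_j$ with $j\ge l$ is nonpositive. Summing the errors gives $\mu_l\le C\theta_l^{-1/4}$. Since $\delta_{l_0}=0$, we get $\delta_l\le C\theta_l^{3/4}$, uniformly in $M$.

As in lemma \ref{hull}(b), convexity now shows that $z_M$ converges as $M\to\infty$. The limit stays within $Ct^{3/4}$ of $P_a$, and has speed $|a|$ by lemma \ref{path}(b). Let $x_a$ be the ray from $\bp$ asymptotic to it. Since $P_{sa}(t)=P_a(st)$, we have $x_{sa}=sx_a$.

Suppose that $x_a$ stays within bounded distance of $X_\alpha$ for some curve $\alpha$. Then $d(P_a(t),X_\alpha)=o(t)$. During $[t_n,\kappa t_n)$ the projection of $P_a$ to $\phi_nY_{n,i}$ moves a distance comparable to $t_n$. By (P1), for large $n$ the curve $\phi_n^{-1}\alpha$ cuts none of the $Y_{n,i}$. It is then fixed by $\phi_n^{-1}\phi_{n+1}$, so it is independent of $n$. This contradicts lemma \ref{model}. By proposition \ref{dich}, $x_a$ has an ending lamination in $\EL(S)$, and $\pi_SP_a(t)$ converges to it.

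Finally, let $t=\sqrt{p_np_{n+1}}$, where $n$ is large and moves $n$ and $n+1$ are not a marked pair. Lemma \ref{path}(a) then applies to $P_a(t)$ and $P_{a'}(t)$. It shows that their distance is $t|a-a'|+O(1)$ and that their projections to $\CC(S)$ are near each other. The remaining assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{real}}

Put $\lambda=\lambda(N)$. By lemma \ref{track} and the dimension bound in theorem \ref{main}, we have $k(\lambda)=k$. The map $a\mapsto x_a$ is then the restriction of an orthogonal map $\iota$ of $\R^k$, and $\iota\Gamma\subset\Gamma(\lambda)$.

\emph{There are no other rays.} Suppose that $\iota\Gamma\ne\Gamma(\lambda)$. Then $\iota a^*$ is interior to $\Gamma(\lambda)$ for some $a^*\in\partial\Gamma$. Choose $\eps>0$ with the following property: for every interior point $a$ of $\Gamma$ close to $a^*$, the box with corners $\iota a$ and $(1+\eps)\iota a$ lies in $\Gamma(\lambda)$, and its edges have length at least $2\eps^2$.

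By theorem \ref{main}(ii), for large $t$ the points $P_a(t)$ and $P_a((1+\eps)t)$ are within $o(t)$ of two points of a stratum $E_1\times\dots\times E_k\times E_0$. These agree in $E_0$, and are at least $\eps^2t$ apart in each other factor. Call a domain \emph{used} if it equals $\phi_nY_{n,i}$ for some $i$ and some $n$ such that $[t_n,t_{n+1})$ meets $[t,(1+\eps)t]$. By lemma \ref{path}(a), the two points of $P_a$ have nearby projections to all unused domains. By (P2) and (P3), each of $E_1,\dots,E_k$ therefore contains a used domain, and the projection distances in the used domains that it contains add up to at least $\eps^2t/C$.

First choose $t$ so that $[t,(1+\eps)t]$ contains no $t_n$. There are exactly $k$ used domains, so there is one in each of $E_1,\dots,E_k$. Lemma \ref{path}(a) gives $a_i\ge\eps/C$ for every $i$, with $C$ independent of $a$.

Next suppose that $c_{ij}>0$ and $a_i/(c_{ij}a_j)<1+\eps$. We can then take $t$ to be a fixed multiple of $t_n$ such that $t<t_n<t_{n+1}<(1+\eps)t$, where moves $n$ and $n+1$ form a late marked $(i,j)$-pair. There are $k+2$ used domains. Four of them are the images under $\phi_{n+1}$ of the domains $Y_i,Y_i',Y_j,Y_j'$ of the pair, and we keep the same names for these images.

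The domain $Y_i$ is used only before $t_n$, and $Y_j'$ only after $t_{n+1}$. So in each of them the two points have projections at distance comparable to $t$. By (P1), each lies in one of $E_1,\dots,E_k$. They overlap, so they lie in the same one. Since $Y_i'$ overlaps $Y_i$ and $Y_j$ overlaps $Y_j'$, neither $Y_i'$ nor $Y_j$ can lie in a different one. Thus at most $k-1$ of the factors $E_1,\dots,E_k$ contain a used domain, a contradiction.

Letting $a\to a^*$, we find that $a_i^*>0$ and $a_i^*\ge(1+\eps)c_{ij}a_j^*$ for all $i\ne j$. So $a^*$ is interior to $\Gamma$, contrary to its choice. Hence $\Gamma(\lambda)=\iota\Gamma$ for every $N$.

\emph{Unique ergodicity.} Give $\mathbb Z^{\mathbb N}$ the product topology, and fix a unit vector $a$ in the interior of $\Gamma$. We claim that $N\mapsto\lambda(N)$ is continuous. If $N'$ is close to $N$, the two paths $P_a$ agree for a long time, and the corresponding rays $x_a'$ and $x_a$ are within $Ct^{3/4}$ of each other during that time. By \eqref{depth}, any given $h\in\W(x_a)$ then belongs to $\W(x_a')$. So any given vertex of $H(x_a)$ belongs to $H(x_a')$ when $N'$ is close enough to $N$. The claim follows from proposition \ref{dich}.

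Fix a metric on the space of projective measured laminations. Let $\mathcal O_l$ be the set of $N$ for which the set of projective measures on $\lambda(N)$ has diameter less than $1/l$. By continuity and Klarreich's theorem, $\mathcal O_l$ is open.

It is also dense. Increasing a single entry $N_n$ by $M$ replaces $\lambda(N)$ by $\tw_\delta^M\lambda(N)$, where $\delta=\phi_n\gamma_Y$ and $Y=Y_{n-1,i(n)}$. Every measure on $\lambda(N)$ has positive intersection number with $\delta$. So as $M\to\infty$, the twisted measures converge projectively to $\delta$, uniformly on the compact set of projective measures on $\lambda(N)$. Since $n$ can be taken arbitrarily large, $\mathcal O_l$ is dense.

By Baire's theorem some $N$ lies in every $\mathcal O_l$. For this $N$ the lamination $\lambda(N)$ is uniquely ergodic, and theorem \ref{real} is proved. \qed

\begin{thebibliography}{BMM}
\bibitem[BP]{BP} K. Baker and A. Pixley, \emph{Polynomial interpolation and the Chinese remainder theorem for algebraic systems}, Math. Z. 143 (1975).
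\bibitem[Ba]{Ba} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported 1 (1988).
\bibitem[Be]{Be} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).
\bibitem[BDM]{BDM} J. Behrstock, C. Dru\c{t}u and L. Mosher, \emph{Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity}, Math. Ann. 344 (2009).
\bibitem[BM1]{BM1} J. Behrstock and Y. Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. 167 (2008).
\bibitem[BM2]{BM2} J. Behrstock and Y. Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. Lond. Math. Soc. 84 (2011).
\bibitem[Bo]{Bo} B. Bowditch, \emph{Large-scale rank and rigidity of the Weil-Petersson metric}, Groups Geom. Dyn. 14 (2020).
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
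\bibitem[Br]{Br} J. Brock, \emph{The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).
\bibitem[BrM]{BrM} J. Brock and H. Masur, \emph{Coarse and synthetic Weil-Petersson geometry: quasi-flats, geodesics, and relative hyperbolicity}, Geom. Topol. 12 (2008).
\bibitem[BMM]{BMM} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil-Petersson geodesics I: ending laminations, recurrence, and flows}, Geom. Funct. Anal. 19 (2010).
\bibitem[BMo]{BMo} J. Brock and B. Modami, \emph{Recurrent Weil-Petersson geodesic rays with non-uniquely ergodic ending laminations}, Geom. Topol. 19 (2015).
\bibitem[CK]{CK} C. Croke and B. Kleiner, \emph{The geodesic flow of a nonpositively curved graph manifold}, Geom. Funct. Anal. 12 (2002).
\bibitem[DW]{DW} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil-Petersson isometries}, Amer. J. Math. 125 (2003).
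\bibitem[FFH]{FFH} T. Fern\'os, D. Futer and M. Hagen, \emph{Homotopy equivalent boundaries of cube complexes}, arXiv:2303.06932.
\bibitem[H]{H} Z. Huang, \emph{On asymptotic Weil-Petersson geometry of Teichm\"uller space of Riemann surfaces}, Asian J. Math. 11 (2007).
\bibitem[K]{K} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022).
\bibitem[Mas]{Mas} H. Masur, \emph{Extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).
\bibitem[MM1]{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).
\bibitem[MM2]{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).
\bibitem[Mo]{Mo} B. Modami, \emph{Asymptotics of a class of Weil-Petersson geodesics and divergence of Weil-Petersson geodesics}, Algebr. Geom. Topol. 16 (2016).
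\bibitem[P]{P} H. Petyt, \emph{Mapping class groups are quasicubical}, arXiv:2112.10681.
\bibitem[W1]{W1} S. Wolpert, \emph{Geometry of the Weil-Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry VIII (2003).
\bibitem[W2]{W2} S. Wolpert, \emph{Geodesic-length functions and the Weil-Petersson curvature tensor}, J. Differential Geom. 91 (2012).
\end{thebibliography}
\end{document}
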